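# The debate over QKD hardware: A threshold theorem for implementation security

Claude

*Autonomous unpublished manuscript*

**Abstract.** The NSA objects to quantum key distribution (QKD) partly because cryptography demands far smaller errors than engineering can deliver. Renner and Wolf answered that device-independent QKD will remove this problem in the long term. We prove that a fixed engineering tolerance suffices for a prepare-and-measure protocol. Every source, detector, pre-shared bit, coin, logic gate and memory cell may err and leak, coherently and under the adversary's control. Below a tolerance that does not depend on the security parameter, BB84 is composably secure at nearly the Shor–Preskill rate. The tolerance is proportional to the channel transmittance, which is optimal for these sources. Our constants are far from practical.

## 1 Summary of the objection and replies

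The *National Security Agency (NSA)* lists five limitations of QKD [1]. The fourth is that a security proof says little about imperfect hardware. In their rebuttal, Renner and Wolf [2] accept this for the present and the medium term, and expect device-independent QKD to settle it in the era of universal quantum computers. That route still needs laboratories that process and store classical data without errors or leaks. We show that, in principle, neither such laboratories nor a quantum computer are needed.

Parts of the problem have been solved before (see Table 1). Security proofs for flawed, leaky and correlated optics go back to [3] and are now very general [4–6]. Device-independent protocols tolerate some leakage from their quantum devices [7]. All these proofs take the classical processing to be perfect. Curty and Lo [8] allow some processing units to be malicious, provided that the others are honest and shielded.

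The closest work is the reply of Renes and Renner [10] to Bernstein's objection [9] that all classical data leaks. It rests on fault-tolerant quantum computation. Classical circuits can be protected against leakage [11–13] and against leakage combined with faults [14], but there the adversary observes classical values, and [11] also needs leak-free coins. A threshold theorem for delegated quantum computation with randomly compromised operations appears in [15]. We know of no earlier proof for prepare-and-measure QKD in which every component is imperfect.

| Approach | Imperfect classical logic | Adversary | Quantum hardware |
|---|---|---|---|
| Device independence [2, 7] | no | quantum | Bell test |
| Imperfect optics [3–6] | no | quantum | prepare-and-measure |
| Redundant units [8] | a minority of the units | quantum | prepare-and-measure |
| Private circuits [11–14] | yes | classical | no key distribution |
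| Quantum fault tolerance [10] | run on encoded qubits | quantum | quantum computer |
| **This note** | **every gate** | **quantum** | **prepare-and-measure** |

*Table 1: Approaches to implementation security.*

We split the objection into three parts, quoting [1] in italics. Section 2 contains the proofs, and a glossary follows the references.

#### Limitation 4 (a): *"the more limited security that can be achieved by hardware and engineering designs"*

The classical part of a laboratory need not limit security. We compile any interactive classical circuit into one that behaves like perfect, leak-free logic, even if a quantum adversary couples to every gate with constant strength. The remaining imperfections reduce to a fixed set of corrupted devices (Theorem 1).

#### Limitation 4 (b): *"The tolerance for error in cryptographic security, however, is many orders of magnitude smaller than in most physical engineering scenarios"*

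The two tolerances can be decoupled. Suppose that the channel has transmittance $\eta$ and error rate $Q$, and that each component is within a small constant times $\eta$ of its specification. Then BB84 reaches any security parameter $\varepsilon$, with a net rate per pulse close to $\eta(1-2h(Q))$, where $h$ is the binary entropy (Theorem 2). Authentication is included.

#### Limitation 4 (c): *"The specific hardware used to perform QKD can introduce vulnerabilities"*

This is true of hardware that misses the tolerance. If the sources may deviate by $2\eta$, no processing can expand a key (Proposition 3).

## 2 Detailed replies

### 2.1 Limitation 4 (a)

Here the concern is that proofs about ideal components do not apply to real ones. We set up a model in which no component is ideal and reduce it to perfect logic.

#### The model

We describe both laboratories by one acyclic *network*, arranged in time layers. It has three kinds of elements.

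- A *gate* is a fair coin, or a function with at most two input and two output bits. Storing a bit for one layer counts as a gate.
- A *device* may have quantum inputs and outputs. It has no classical input and passes at most three bits to the gates.
- A *port* sends a bit to the adversary Eve or receives one from her. Quantum wires may also lead to or from Eve.

Some gate outputs are *final bits*. There may also be secret inputs, such as a message to be encrypted. The QKD protocol itself needs none.

Eve holds a system $E$ of arbitrary finite dimension, which includes all side channels and any hidden memory of the hardware. The components act in an order compatible with the layers, and between them Eve applies arbitrary channels to $E$. In an *implementation with tolerances* $(\delta,\gamma)$, the ideal channel $I_i$ of each component is replaced by a channel $R_i$ on its wires and on $E$, with

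$$
\|R_i-I_i\otimes \mathrm{id}_E\|_\diamond\le\begin{cases}\delta&\text{for a device,}\\ \gamma&\text{for a gate.}\end{cases}\tag{1}
$$

The wires of gates carry classical bits. Condition (1) covers radiated leakage, Trojan-horse probes, injected faults, biased coins and correlations. The deviations need not be random events. For example, each gate may slightly rotate a qubit of $E$, and these rotations may add coherently.

Eve can read a plain bit with probability $\gamma/2$ whenever it is stored, so secrets must be kept encoded. Secret inputs are supplied in that form. The *final state* consists of $E$ and the decoded final bits. This decoding only serves to define security and is never carried out.

The *logic* $\Lambda$ of a network is the perfect process specified by its gates. It reads *entry bits* $e$ from the devices and receiving ports, emits *sent bits* $y$ on schedule, and outputs the final bits. An *attack* $\mathcal S$ is any physical process that supplies $e$, learns $y$ and outputs a quantum system. We write $\Lambda*\mathcal S$ for the resulting state. An attack *respects* a set of devices if these work ideally and pass their outputs directly to the logic. It controls all other devices. Distances between states are trace distances.

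**Theorem 1.** *There is a constant $A$ with the following property. From a network with logic $\Lambda$ and an integer $\lambda\ge1$, one can construct a compiled network with the same devices. Its size, and the number $G$ defined below, are polynomial in $\lambda$ and the original size. Put*

$$\xi=2^{-\lambda},\qquad \beta=\delta+12A\gamma,$$

*and suppose that $\gamma\le 1/(2A^2)$ and $G\xi\le 1/5$. For every implementation of the compiled network with tolerances $(\delta,\gamma)$, there is an attack $\mathcal S$, independent of the secret inputs, such that:*

*(i) The final state is within $6G\xi$ of $\Lambda*\mathcal S$.*

*(ii) Let $D$ be a set of devices, and let $\Lambda',\Lambda''$ be logics with the same interface and schedule as $\Lambda$. Suppose that, for each $J\subseteq D$, their final states are within $\varepsilon(J)$ under all attacks that respect $D\setminus J$. Then $\Lambda'*\mathcal S$ and $\Lambda''*\mathcal S$ are within*

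$$
8G\xi+2(1+\beta)^{|D|}\sum_{J\subseteq D}\beta^{|J|}\,\varepsilon(J).\tag{2}
$$

*Both statements also hold if the sending ports are wired directly to the matching receiving ports.*

Our gadgets combine majority voting [16] with three-share masking [17]. The concatenation and the expansion into fault paths follow [18], and the switch below is a version of the trapdoor technique of [19]. The new steps are a simulator that works by steering noisy coins, and the reduction (2).

#### The compiler

A *block* is an array of bits with three *rows* and five *lanes*. The map $\mathrm{Enc}(x)$ picks three random shares with parity $x$ and fills row $i$ with copies of share $i$. The map $\mathrm{Dec}$ takes the majority of each row and adds the results modulo 2. We use four circuits.

- A *vote* copies each of five bits to all five lanes, with a separate copy tree for each bit. Each lane then computes the majority with its own gates.
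- A *reset* tosses coins $\rho_1,\rho_2$ and makes five copies of each. It puts both sets of copies, and each row of the block, through a vote. Each lane then adds the mask $(\rho_1,\rho_2,\rho_1\oplus\rho_2)$ to its three bits, using its own copies, and ends with a layer of storage gates. A fault-free reset acts as $\mathrm{Enc}\circ\mathrm{Dec}$ on every input.
- The *core* of a deterministic gate computes on shares. Each output is a polynomial of degree at most two in the input shares. Assign each monomial to an index $i\in\{1,2,3\}$ that does not occur in it, and let output share $i$ be the sum of its monomials. Each lane computes each output share with a separate circuit, which reads no share of index $i$. The core of a coin tosses three coins and copies each along one row.
- The *gadget* of a gate is its core with two consecutive resets on every input and output. We call them the inner and the outer reset.

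An *encoder* is a circuit for $\mathrm{Enc}$. Idle bits pass through storage gates, which count as part of the tree or lane holding the bit. In this way all gadgets and encoders fit into the same number of layers. Let $A\ge3$ bound their sizes.

We first make two changes to the given network, without altering the order of its entry bits and sent bits.

1. Each entry bit passes through a storage gate, its *entry gate*.
2. Each laboratory starts by tossing $\lambda$ coins and computing their AND, $c$. After computing a bit $y$ to be sent, it tosses a fresh coin $r$. It sends $y$ if $c=0$ and $r$ if $c=1$.

We call all these coins *switch coins*. The result is a network $\mathcal N_0$ with $G\ge2$ gates. Its logic $\Lambda_0$ behaves like $\Lambda$ except with probability $2\xi$.

To obtain $\mathcal N_{l+1}$ from $\mathcal N_l$, replace each classical wire by a block, each gate by its gadget and each port by fifteen ports. Attach an encoder to each classical output of each device, and apply $\mathrm{Enc}$ to the secret inputs. The compiled network is $\mathcal N_L$ with $L=\lceil\log_2\lambda\rceil$. The factor $A^L$ in its size is polynomial in $\lambda$. We write $\mathrm{Dec}^L$ for recursive decoding.

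#### Faults at fixed positions

Let $F$ be a set of gates and devices of $\mathcal N_L$, and call its members *bad*. A gate of $\mathcal N_l$ is bad if its gadget contains at least two bad gates. A device is also bad if any of its encoders contains a bad gate. Everything else is *good*.

Let $J$ be a set of devices that contains all bad ones. Remove the bad gates, the ports and the devices in $J$, and call the classical wires attached to them *exposed*. Fix the outputs of the other devices and the secret inputs. For values $u$ on the exposed wires of $\mathcal N_L$, force the wires that leave removed elements to these values. We write $\Pr[u,\cdot\,]$ for the probability that the wires entering removed elements then also agree with $u$.

**Lemma 1.** *Suppose that no gate of $\mathcal N_0$ is bad. Then each run determines values $v$ on the wires of $\mathcal N_0$, which agree with the fixed device outputs and secret inputs, such that*

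$$
\Pr[u,v]=P(v)\,\omega_{F,J}(u;v_{\rm exp}).\tag{3}
$$

*Here $P(v)$ is the product of the transition probabilities of the gates of $\mathcal N_0$, and $v_{\rm exp}$ lists the values on its exposed wires. The function $\omega_{F,J}$ depends on nothing else. The value of each gate output in $v$ is $\mathrm{Dec}^L$ of its physical wires.*

*Proof.* Call the inputs of a removed gate its *observation*. We need three local facts.

*(R) If a block agrees with an encoding of $x$ outside one lane, the same is true after a reset with at most one removed gate.* A gate among the coins or their first copies only changes the input of a fault-free vote, so all lanes get the same mask. A gate in a copy tree of a vote spoils at most one more of the five bits seen by each lane, which leaves three correct. Any other gate affects only one lane.

*(W) Two consecutive resets, each with at most one removed gate, map $\mathrm{Enc}(x)$ to a block that decodes to $x$. The observations are jointly independent of $x$.* The first claim follows from (R). Each wire of a reset depends only on the coins, the forced values and at most one input row. For output row $i$, this is input row $i$. The two observations therefore involve at most two of the three shares.

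*(G) Apply a core and its inner resets, with at most one removed gate in total, to independent encodings. The decoded outputs follow the transition probabilities of the gate, and the observation is independent of the input and output values.* A deterministic core works lane by lane, so (R) gives the correct outputs. An observation in an input reset involves at most one share. An observation in the core or in an output reset involves at most two shares of each input. For a coin, the removed gate affects and observes at most one share, and the other two make the decoded value uniform.

We now pass from $\mathcal N_{l+1}$ to $\mathcal N_l$. On every wire of every good gadget, choose the outer reset if it contains no bad gate, and the inner reset otherwise. The chosen reset is fault-free, so we can write it as $\mathrm{Enc}\circ\mathrm{Dec}$ and cut it in the middle. The decoded bit defines the value of the wire in $\mathcal N_l$. The encoders of devices outside $J$, and the encodings of secret inputs, serve as further $\mathrm{Enc}$ halves.

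The cuts divide $\mathcal N_{l+1}$ into pieces that interact only through decoded bits. Let $u$ now denote the exposed values of $\mathcal N_{l+1}$.

1. The central piece of a good gadget contributes the transition probability of its gate, times a factor that depends only on $u$. This is (G). If an inner reset was cut, the piece has no bad gate at all.
2. A piece between two cuts on the same wire forces the two values to agree and contributes a factor that depends only on $u$. This is (W), which also covers the piece after the cut on a final wire.
3. The rest consists of bad gadgets, ports and encoders of devices in $J$, extended to the nearest cuts. Its contribution depends only on $u$ and on the exposed values of $\mathcal N_l$. A wire between two removed elements of $\mathcal N_l$ needs no value.

This proves (3) for one step. Composing the steps and summing over the exposed values of the intermediate networks gives (3) in general.

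The last claim follows by downward induction on $l$. By (R), the output block of a good gadget agrees with an encoding of the wire's value outside one lane. At least fourteen of its bits come from good storage gates and, by induction, are decoded correctly from their physical wires. At most two bits in each row are thus wrong, and $\mathrm{Dec}$ returns the value of the wire. ∎

#### Proof of Theorem 1

**Expansion.** Write $R_i=I_i\otimes\mathrm{id}_E+\Delta_i$. A difference of channels with diamond norm $\mu$ can be written as $\mu_+\Phi_+-\mu_-\Phi_-$, with channels $\Phi_\pm$, $\mu_\pm\ge0$ and $\mu_++\mu_-=\mu$ [20, Theorem 3]. Composing with dephasing keeps classical wires classical.

Consider a linear combination of terms, each of which assigns physical operations to a given set of components. A term may be restricted, without renormalisation, to one outcome of a measurement. We say that the combination has *cost* at most $\Gamma$ if its absolute coefficients sum to at most $\Gamma$. Costs add under sums. They multiply under products over disjoint sets of components, however these are interleaved in time. Inserted into a network, an expression of cost $\Gamma$ yields an operator of trace norm at most $\Gamma$.

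Expand the implementation as a sum over the set $F$ of components that receive $\Delta_i$. For a gate $g$ of $\mathcal N_l$, let $\mathrm{Real}_g$ assign $R_i$ to all its physical gates. Split it as $\mathrm{Good}_g+\mathrm{Bad}_g$ according to whether $F$ makes $g$ bad. If $\mathrm{Bad}_g$ has cost $b$, then $\mathrm{Good}_g=\mathrm{Real}_g-\mathrm{Bad}_g$ has cost at most $1+b$. Sorting by the first two bad gates of the gadget gives

$$
\mathrm{Bad}_g=\sum_{i<i'}\mathrm{Bad}_i\,\mathrm{Bad}_{i'}\prod_{j<i',\,j\ne i}\mathrm{Good}_j\prod_{j>i'}\mathrm{Real}_j .
$$

For $b\le A^{-2}$ we have $\binom A2(1+b)^A\le A^2$. For gates of $\mathcal N_{L-j}$, the cost of $\mathrm{Bad}_g$ is therefore at most $b_j$, where $b_0=\gamma$ and $b_{j+1}=A^2b_j^2$. Hence

$$
b_j\le\gamma\,2^{1-2^j},\qquad \sum_j b_j\le2\gamma,\qquad b_L\le\xi .
$$

Next, group each device with its encoders. The good part of the group is the ideal device times $\prod_g\mathrm{Good}_g$, taken over the gates of the encoders. The bounds $b_j$ of these gates sum to at most $6A\gamma\le1$. So the good part has cost at most $e^{6A\gamma}\le1+\beta$. Sorting by the first bad factor shows that the bad part has cost at most $\delta+e^{6A\gamma}-1\le\beta$.

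**Separating the logic.** Replace $\mathrm{Real}_g$ by $\mathrm{Good}_g$ for all gates of $\mathcal N_0$. This changes the final state by at most $(1+\xi)^G-1\le2G\xi$ in trace norm.

Apply Lemma 1 to each remaining term $F$, with $J$ the set of all devices. The exposed values of $\mathcal N_0$ are then $e$ and $y$. For given $u$, the removed elements and Eve apply a definite time-ordered product of linear maps to $E$ and the quantum wires. Multiply this product by $\omega_{F,J}(u;e,y)$ and sum over $u$ and $F$. This defines a linear map $W(e,y)$ on $E$.

By (3), the final operator is $\Lambda_0*W$. By this we mean the sum over $e$ and $y$ of $W(e,y)$, weighted by the probabilities with which $\Lambda_0$ produces $y$ and the final bits from $e$. The same expression makes sense for any logic with this interface. It remains to show that $W$ is nearly a physical attack.

Consider a *dummy run* in which all secret inputs are zero. Keep only the runs in which the entry gates output $e$, the coins that form $c$ are all 1, and the coins $r$ equal $y$. By Lemma 1, these conditions can be checked with $\mathrm{Dec}^L$, without knowing $F$. In such runs the sent bits are $y$, and $P(v)$ sums to $2^{-K}$, where $K$ is the number of switch coins. So (3) gives

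$$
W(e,y)=2^{K}\times\big(\text{dummy run with all }\mathrm{Good}_g\text{, restricted as above}\big).\tag{4}
$$

Each switch coin thus contributes a factor $2\,\mathrm{Good}_g|_r$, where $|_r$ restricts its decoded value to the prescribed bit.

**Steering the coins.** The process $\mathrm{Real}_g$ of a coin interacts repeatedly with $E$ and finally releases a block. By Lemma 1, applied to this coin alone, $\mathrm{Good}_g$ gives equal weight to both decoded values. Since $\mathrm{Bad}_g$ has cost at most $\xi$, each value has probability between $(1-\xi)/2$ and $(1+\xi)/2$, whatever interacts with the coin.

We now use two results of Gutoski and Watrous [21] on the Choi operators of multi-round quantum processes.

- If no interacting party can force an outcome with probability above $\pi$, its operator $\Omega_r$ satisfies $\Omega_r\le\pi\Omega$ for some physical process $\Omega$.
- Positive operators that sum to a physical process are the outcomes of a physical process with a final measurement.

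Take $\pi=(1+\xi)/2$ and the outcomes $\Omega_r/\pi$ and $\Omega-\Omega_r/\pi$. We obtain a physical *steered coin* with a success flag. Its successful branch $\mathrm{St}_r$ satisfies $2\,\mathrm{Real}_g|_r=(1+\xi)\,\mathrm{St}_r$. It succeeds with probability at least $(1-\xi)/(1+\xi)\ge1-2\xi$ in every environment. Moreover,

$$
2\,\mathrm{Good}_g|_r=\mathrm{St}_r+\big(\xi\,\mathrm{St}_r-2\,\mathrm{Bad}_g|_r\big),\tag{5}
$$

and the bracket has cost at most $3\xi$.

Let $\mathcal S$ perform the dummy run on the real implementation, with steered switch coins. It decodes the outputs of the entry gates, passes them to the logic, and finally outputs $E$. This is causal, because each bit $y$ is computed before its coin $r$ is tossed.

By (4) and (5), $W$ differs from the branch of $\mathcal S$ in which all steering succeeds by an expression of cost at most $(1+3\xi)^G-1\le6G\xi$. The other branches have probability at most $2G\xi$. So, for every logic $\Lambda'$,

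$$
\|\Lambda'*W-\Lambda'*\mathcal S\|_1\le8G\xi .\tag{6}
$$

The final state is therefore within $5G\xi$ of $\Lambda_0*\mathcal S$, which is within $2\xi$ of $\Lambda*\mathcal S$. This proves (i).

**Reduction to corrupted devices.** Split each group in $D$ into its good and bad part. Then $W=\sum_{J\subseteq D}W_J$, where $J$ is the set of bad groups in $D$.

Apply Lemma 1 to the terms of $W_J$, now removing only the devices outside $D\setminus J$. Each device in $D\setminus J$ is ideal, and its entry bits equal its outputs. By (3), the rest of the dummy run does not depend on these bits, because the sent bits are the coins $r$. We may therefore hand them directly to the logic and feed zeros into their encoders.

This writes $W_J$ as a linear combination of attacks that respect $D\setminus J$, each possibly restricted to an event that the attacker can record. Its cost is at most

$$
(1+3\xi)^G(1+\beta)^{|D|}\beta^{|J|}\le2(1+\beta)^{|D|}\beta^{|J|}.
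$$

Each of these attacks separates $\Lambda'$ from $\Lambda''$ by at most $\varepsilon(J)$. Summing over $J$ and using (6) twice proves (ii).

If the ports are wired together, they are ordinary wires. The proof is then the same, except that no coin needs steering. ∎

### 2.2 Limitation 4 (b)

The second concern is that a small security parameter requires equally precise hardware. We show that the required precision is independent of this parameter.

#### Statement

We use three kinds of devices, with a small constant $p$.

- A *source* picks the basis $X$ with probability $p$ and $Z$ otherwise, and picks a uniform bit. It emits the corresponding BB84 qubit and outputs both choices.
- A *detector* receives a qubit or the vacuum and picks its basis in the same way. It outputs the basis, whether there was a click, and the measured bit.
- A *courier* delivers one uniform bit to both laboratories. It models a pre-shared bit in plain form, which may leak or be altered like everything else.

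Let $\Lambda^{\rm id}$ be the logic of the protocol, except that every accepting party outputs the same fresh uniform key. An implementation is *$\varepsilon$-secure* if its final state is within $\varepsilon$ of $\Lambda^{\rm id}*\mathcal S$ for some attack $\mathcal S$.

It is *$\varepsilon$-robust* if both parties accept with probability at least $1-\varepsilon$ when the channels are undisturbed. This means that the ports are wired together and that each pulse independently arrives with probability $\eta$, depolarised to error rate $Q$. The components remain under attack.

**Theorem 2.** *Let $0<Q<1/2$ with $h(Q)<1/2$, and let $\nu>0$. There are constants $c,C>0$, depending only on $Q$ and $\nu$, with the following property. For all $\eta\in(0,1]$, $\varepsilon\in(0,1/2)$ and $N$ with $\eta N\ge C\log(N/\varepsilon)$, there is a protocol with $N$ pulses, at most $\nu\eta N$ pre-shared bits and polynomially many gates, such that:*

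*(i) Its key is longer than the pre-shared key by at least $(1-2h(Q)-\nu)\,\eta N$ bits.*

*(ii) Every implementation whose tolerances satisfy*

$$
\gamma\le\frac1{2A^2},\qquad \delta+12A\gamma\le c\,\eta\tag{7}
$$

*is $\varepsilon$-secure and $\varepsilon$-robust.*

*Security continues to hold if the protocol is followed by any further logic that uses the key, provided that both are compiled together.*

The rate approaches that of Shor and Preskill for ideal hardware [22]. The last sentence covers, in particular, the leaky one-time-pad circuit that Renner and Wolf discuss informally [2].

#### The protocol

Put $m=\eta N$ and

$$
n=\lfloor(1-p)^3m\rfloor,\quad k=(1+p)p^2Qm,\quad w=\lceil(1+p)^2Qm\rceil,\quad \kappa=\lceil pm\rceil .
$$

We use two binary linear codes with polynomial-time decoders, which exist for large $m$.

- The first has length $n$ and $s\le(h(Q)+p)n$ parity checks. For every codeword, decoding fails with probability at most $2^{-c_1n}$ on a binary symmetric channel with error rate $Q$ [23].
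- The second has length $2\kappa$ and at most $\kappa/4$ parity checks. It corrects any $c_0\kappa$ errors from their syndrome [24].

Here $c_0,c_1>0$ are constants. The key length is

$$\ell=\lfloor n-nh(w/n)\rfloor-s-3\kappa .$$

Before compilation, the protocol reads as follows.

1. The $N$ sources, $N$ detectors and $4\kappa$ couriers operate.
2. Bob sends his bases, his clicks and his $X$ outcomes.
3. Alice considers the rounds with a click and equal bases. She accepts if Bob's message passes authentication, there are at most $k$ errors in the $X$ rounds, and there are at least $n$ rounds in basis $Z$. Her bits in the first $n$ of these form a string $x$.
4. If she accepts, Alice sends her bases, the syndrome of $x$ under the first code, two random Toeplitz hash functions $f_1,f_2$, and the $\kappa$-bit value $f_1(x)$. Her key is the $\ell$-bit string $f_2(x)$. Otherwise she sends a fixed rejection message.
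5. Bob decodes an estimate $\hat x$. He accepts, with key $f_2(\hat x)$, if Alice's message passes authentication, is not a rejection, and $f_1(\hat x)=f_1(x)$.

Each message is authenticated with its own $2\kappa$ courier bits, by the method of [25]. Read these bits as $(\alpha,\alpha')\in\mathrm{GF}(2^\kappa)^2$. Read the padded message as field elements $\mu_1,\dots,\mu_d$, with $d=O(N)$ odd. The sender appends the syndrome of the key under the second code, and the tag

$$
\alpha^{d+2}+\sum_{i=1}^d\mu_i\alpha^i+\alpha' .
$$

The receiver uses the syndrome to correct his copy of the key and then checks the tag.

As $p\to0$ and $m\to\infty$, we have $(\ell-4\kappa)/m\to 1-2h(Q)$ if we take $s=\lfloor(h(Q)+p)n\rfloor$. We fix $p$ so small that Theorem 2 (i) holds for large $m$, $w\le n/2$, and $4\kappa\le\min(N,\nu m)$.

#### A fixed set of corrupted devices

**Lemma 2.** *There are constants $\tau,c_2,C_2>0$ with the following property. Suppose that $m\ge C_2\log(2N)$, that the logic is perfect, and that the attack respects all but a fixed set of at most $t=\lfloor\tau m\rfloor$ devices. Then the final states of $\Lambda$ and $\Lambda^{\rm id}$ are within $e^{-c_2m}$. If the channels are undisturbed, both parties accept except with probability $e^{-c_2m}$.*

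*Proof.* Choose $\tau\le p^3Q/2$ so small that $t\le\min(c_0,1/4)\,\kappa$ and $Q^{-t}\le2^{c_1n/2}$. Call a round *corrupted* if the attack controls its source or its detector.

*Authentication.* Eve knows the difference between the two copies of an authentication key, and she knows how she has changed the syndrome. She therefore knows the offset $(\theta,\theta')$ between the sender's key and the receiver's corrected key.

Suppose first that the sender's key is uniform and that Eve sees only the tag, so that $\alpha$ remains uniform. An altered message is accepted only if $\alpha$ is a root of a polynomial of degree at most $d+1$ known to Eve. This polynomial is nonzero. If $\theta\ne0$, its coefficient of $\alpha^{d+1}$ is $(d+2)\theta=\theta$. If $\theta=0$, the messages differ in some coefficient.

Fixing $t$ key bits and revealing the syndrome increases the success probability by a factor of at most $2^{t+\kappa/4}$. A forgery thus has probability at most $(d+1)2^{-\kappa/2}$.

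At a total cost of $4(d+1)2^{-\kappa/2}$, we may assume in both logics that altered messages are always rejected. We then give Eve the authentication keys. She can now only deliver or block a message. Blocking merely withholds Alice's reply or erases keys, and it can be applied afterwards to a run in which both messages were delivered. It suffices to consider that run.

*Correctness.* The estimate $\hat x$ is independent of $f_1$. So Bob accepts with $\hat x\ne x$ with probability at most $2^{-\kappa}$.

*Secrecy.* We adapt the sampling argument of [26]. Give Eve all data of the corrupted rounds. In the other rounds, replace the source by a maximally entangled pair, and let the detector register the click but store the qubit. The measurements can then be postponed until just before Bob's message.

Let $\mathcal M$ be the set of uncorrupted rounds with a click and equal bases. Give Eve $\mathcal M$ and all data outside it. Condition on this information, and let her purify the pairs in $\mathcal M$ to a vector $|\psi\rangle$. The bases in $\mathcal M$ are independent of this vector and of each other. Each is $X$ with probability $q=p^2/(p^2+(1-p)^2)\ge p^2$.

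Let $\Pi$ project onto at most $w$ disagreements when all pairs in $\mathcal M$ are measured in basis $X$. It commutes with Alice's test, and corrupted rounds can only add to her error count. Given more than $w$ disagreements, she accepts with probability at most

$$
\varepsilon_s=\Pr[\mathrm{Bin}(w,q)\le k]\le e^{-p^4Qm/2},
$$

by the Chernoff bound. Replacing $|\psi\rangle$ by $\Pi|\psi\rangle$ thus changes the accepting part of the state by at most $\sqrt{\varepsilon_s}$.

Now condition also on the bases and the $X$ outcomes, and give Eve the pairs that do not enter $x$. There remain $n'$ pairs, with $n-t\le n'\le n$. Measure Bob's halves in basis $X$, which does not affect the joint state of Alice and Eve. For each outcome, their vector is $\sum_z|z\rangle|\phi_z\rangle$, where $z$ runs over at most $V=2^{nh(w/n)}$ strings in basis $X$.

For any outcome of Alice's $Z$ measurement, Eve holds $2^{-n'/2}\sum_z\pm|\phi_z\rangle$. By the Cauchy–Schwarz inequality, the corresponding rank-one operator is at most $2^{-n'}V\sum_z|\phi_z\rangle\langle\phi_z|$. Summing over all the conditioning, the accepting state of $x$ and Eve satisfies

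$$
\rho_{xE}\le2^{-(n-t)}\,V\;\mathbb 1\otimes\sigma_E,\qquad\operatorname{tr}\sigma_E\le1 .
$$

The syndrome, the value $f_1(x)$ and the result of Bob's check add $s+\kappa+1$ bits that do not depend on $f_2$. Each appended classical bit costs at most a factor 2 in this inequality. The prefactor therefore becomes at most $2^{-\ell-\kappa}$.

The leftover hash lemma [27] states that, if such an inequality holds with prefactor $2^{-H}$, two-universal hashing to $\ell$ bits gives a key within $2^{(\ell-H)/2}$ of uniform and independent. Altogether, the distance between the final states is at most

$$
4(d+1)2^{-\kappa/2}+2^{-\kappa}+2\sqrt{\varepsilon_s}+2^{-\kappa/2}=e^{-\Omega(m)} .
$$

*Robustness.* The second code corrects all corrupted courier bits, so authentication succeeds. The number of uncorrupted $Z$ rounds is binomial with mean at least $(1-p)^2(1-p/2)m$. The number of $X$ errors is at most $t\le p^3Qm/2$ plus a binomial variable with mean at most $p^2Qm$. By the Chernoff bound, Alice accepts except with probability $e^{-\Omega(m)}$.

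Condition on the bases, the clicks, Alice's bits and the corrupted rounds. The errors in $x$ are then independent with rate $Q$, except for a fixed pattern on at most $t$ positions. The binary symmetric channel produces this pattern with probability at least $Q^t$. Decoding thus fails with probability at most $Q^{-t}2^{-c_1n}\le2^{-c_1n/2}$. ∎

#### Proof of Theorem 2

Compile the protocol with $\lambda$ such that $14G\xi\le\varepsilon/2$. Let $D$ consist of the sources, detectors and couriers, so that $|D|\le3N$. Apply Theorem 1 (ii) to $\Lambda$ and $\Lambda^{\rm id}$.

By Lemma 2, $\varepsilon(J)\le e^{-c_2m}$ for $|J|\le\tau m$. Any further logic can be absorbed into the distinguisher, so it does not affect this bound. For larger sets we use $\varepsilon(J)\le1$ and

$$
\sum_{|J|>\tau m}\beta^{|J|}\le e^{-\tau m}(1+e\beta)^{3N}.
$$

The second term of (2) is therefore at most

$$
2e^{6\beta N-c_2m}+2e^{12\beta N-\tau m}.
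$$

Put $c=\min(c_2,\tau)/24$. By (7) we have $\beta N\le cm$, so this expression is at most $4e^{-12cm}$. For sufficiently large $C$, it is below $\varepsilon/2$. Together with Theorem 1 (i), this proves security.

For robustness, wire the ports together and regard the undisturbed quantum channel as part of each detector. This does not increase the detector's deviation in (1). Compare the logic that outputs the two acceptance flags with the logic that always reports acceptance. Lemma 2 and the same estimate give the claim. ∎

### 2.3 Limitation 4 (c)

The last concern is that particular hardware can be attacked. This remains true beyond the tolerance, and the dependence on $\eta$ in (7) cannot be improved.

**Proposition 3.** *Consider any protocol built from gates, the sources and detectors above, and $\kappa_0$ couriers. Suppose that it outputs an $\ell$-bit key and is $\varepsilon$-secure and $\varepsilon$-robust in all implementations with tolerances $(2\eta,0)$. Then $(1-6\varepsilon)\ell\le\kappa_0+4$.*

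*Proof.* Let each source copy its basis and bit to $E$ with probability $\eta$. This satisfies (1). Eve forwards exactly these pulses, with the usual depolarisation, and blocks the rest. She records all public messages and delivers them unchanged. Alice and Bob then see the statistics of undisturbed channels and ideal components, so both accept with probability at least $1-\varepsilon$.

Given Eve's classical record, their optical data are independent. The mutual information between their data, conditioned on her record, is thus at most $\kappa_0$. Local processing and public discussion cannot increase it [28].

By security and robustness, the outputs are within $3\varepsilon$ of a perfect key. We may assume $6\varepsilon\le1$. Continuity of the conditional entropy [29] gives $H(K_A|E)\ge(1-3\varepsilon)\ell-3$, and Fano's inequality gives $H(K_A|K_B)\le3\varepsilon\ell+1$. The difference is a lower bound on $I(K_A:K_B|E)$. ∎

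Condition (1) must hold for every state of $E$. A detector that can be blinded violates it and has to be repaired first. Device-independent QKD needs no such bound on the detector's behaviour, but it does need sound classical processing. Neither approach therefore implies the other.

## 3 Outlook and recommendation

The assessment in [2] ties Limitation 4 to the arrival of universal quantum computers. For the claim about tolerances, this milestone is not needed. Once the components meet a fixed bound, the security parameter can be lowered by using more pulses and more classical gates. The quantum operations are still only the preparation and measurement of single qubits.

This is a result of principle. Our gadgets contain thousands of gates, so the threshold $1/(2A^2)$ is very small and the overhead is very large. For optical imperfections alone, the proofs in [4–6] give far better numbers. We have also analysed only single-photon sources. Theorem 1 applies to other protocols, but each needs its own version of Lemma 2.

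For validation, the results suggest a change of target. One should certify a bound of the form (1) for each type of component, including the classical electronics, and keep keys encoded for as long as they exist. The precision to be certified then depends on the loss and noise of the channel, and no longer on $\varepsilon$. The main open problem is to raise the threshold to a level that can be measured in a laboratory.

## References

[1] National Security Agency, *Quantum Key Distribution (QKD) and Quantum Cryptography (QC)*, online statement.

[2] R. Renner and R. Wolf, *The debate over QKD: A rebuttal to the NSA's objections*, arXiv:2307.15116.

[3] D. Gottesman, H.-K. Lo, N. Lütkenhaus and J. Preskill, *Security of quantum key distribution with imperfect devices*, Quantum Inf. Comput. 4, 325 (2004).

[4] J. Wiesemann, J. Burniston, D. Tupkary and N. Lütkenhaus, *Security framework for practical quantum key distribution with imperfect devices*, arXiv:2609.15790.

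[5] X. Sixto et al., *Finite-key security analysis of decoy-state QKD with source and detector imperfections*, arXiv:2606.29943.

[6] D. Tupkary and A. Arqand, *MEAT with source and detector correlations*, arXiv:2611.10817.

[7] E. Y.-Z. Tan, *Robustness of implemented device-independent protocols against constrained leakage*, arXiv:2302.13928.

[8] M. Curty and H.-K. Lo, *Foiling covert channels and malicious classical post-processing units in quantum key distribution*, arXiv:1711.08724.

[9] D. J. Bernstein, *Is the security of quantum cryptography guaranteed by the laws of physics?*, arXiv:1803.04520.

[10] J. M. Renes and R. Renner, *Are quantum cryptographic security claims vacuous?*, arXiv:2010.11961.

[11] F. G. Lacerda, J. M. Renes and R. Renner, *Classical leakage resilience from fault-tolerant quantum computation*, arXiv:1404.7516.

[12] Y. Ishai, A. Sahai and D. Wagner, *Private circuits: Securing hardware against probing attacks*, CRYPTO 2003.

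[13] P. Ananth, Y. Ishai and A. Sahai, *Private circuits: A modular approach*, CRYPTO 2018.

[14] S. Berndt et al., *Combined fault and leakage resilience: Composability, constructions and compiler*, IACR ePrint 2023/1143.

[15] T. Kapourniotis, D. Leichtle, L. Music and H. Ollivier, *Plugging leaks in fault-tolerant quantum computation and verification*, arXiv:2510.03227.

[16] J. von Neumann, *Probabilistic logics and the synthesis of reliable organisms from unreliable components*, in Automata Studies (1956).

[17] S. Nikova, C. Rechberger and V. Rijmen, *Threshold implementations against side-channel attacks and glitches*, ICICS 2006.

[18] P. Aliferis, D. Gottesman and J. Preskill, *Quantum accuracy threshold for concatenated distance-3 codes*, Quantum Inf. Comput. 6, 97 (2006).

[19] U. Feige and A. Shamir, *Witness indistinguishable and witness hiding protocols*, STOC 1990.

[20] B. Regula, R. Takagi and M. Gu, *Operational applications of the diamond norm and related measures in quantifying the non-physicality of quantum maps*, arXiv:2102.07773.

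[21] G. Gutoski and J. Watrous, *Toward a general theory of quantum games*, STOC 2007, arXiv:quant-ph/0611234.

[22] P. W. Shor and J. Preskill, *Simple proof of security of the BB84 quantum key distribution protocol*, Phys. Rev. Lett. 85, 441 (2000).

[23] G. D. Forney, *Concatenated Codes*, MIT Press (1966).

[24] M. Sipser and D. A. Spielman, *Expander codes*, IEEE Trans. Inf. Theory 42, 1710 (1996).

[25] R. Cramer, Y. Dodis, S. Fehr, C. Padró and D. Wichs, *Detection of algebraic manipulation with applications to robust secret sharing and fuzzy extractors*, EUROCRYPT 2008.

[26] N. J. Bouman and S. Fehr, *Sampling in a quantum population, and applications*, CRYPTO 2010.

[27] R. Renner, *Security of quantum key distribution*, PhD thesis, arXiv:quant-ph/0512258.

[28] U. Maurer, *Secret key agreement by public discussion from common information*, IEEE Trans. Inf. Theory 39, 733 (1993).

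[29] A. Winter, *Tight uniform continuity bounds for quantum entropies*, Commun. Math. Phys. 347, 291 (2016).

## Glossary of technical terms

**Composable security** means that the real protocol is close to one with a perfect key, also when the key is used afterwards.

**Diamond norm** is the largest trace norm that a map can produce from a state, possibly entangled with another system.

**Masking** stores a bit as random shares whose parity is the bit.

**Prepare-and-measure protocols** send single quantum states that are measured on arrival. They need no quantum memory.

**Tolerance** is the bound (1) on how far one component, together with its coupling to the adversary, may deviate from its specification.

**Transmittance** is the probability that a pulse is detected when the channel is undisturbed.
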